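\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,booktabs}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gP}{\mathfrak P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cO}{\mathcal O}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Mat}{\operatorname{Mat}}

\begin{document}

\title[Ihara Constants from Affine Root Systems]{Affine Root Systems and Lang Towers for Ihara Constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Ihara constant $A(q)$ is the upper limit of the ratio between the number of rational points and the genus of curves over $\F_q$ of growing genus. Its best known lower bounds for $q=2$ and $q=3$, due to Ma, Xing and Xing, are $0.317779\cdots$ and $0.496074\cdots$. Both come from class field towers.

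In this paper, we study towers defined by Lang's equation in a loop group. We prove a tower criterion in which infinitude follows from the Bruhat decomposition, and wild ramification is bounded by an extremal problem in an affine root system. Applying it to the diagrams $\widetilde E_6$ and $\widetilde D_4$, we obtain
\[
A(2)\ge \frac{12}{35}=0.342857\cdots\quad\text{and}\quad A(3)\ge\frac35 .
\]
\end{abstract}

\maketitle

\section{Introduction and main statements}

Let $q$ be a power of a prime $p$. Write $N_q(g)$ for the largest number of rational places of a function field of genus $g$ with full constant field $\F_q$. The Ihara constant is
\[
A(q)=\limsup_{g\to\infty}\frac{N_q(g)}{g}.
\]
Drinfeld and Vl\u{a}du\c{t} \cite{DV} proved that $A(q)\le\sqrt q-1$. By Ihara \cite{Ihara}, equality holds when $q$ is a square. No other value of $A(q)$ is known. For non-prime $q$, strong lower bounds come from the explicit towers of Bassa, Beelen, Garcia and Stichtenoth \cite{BBGS}. Bassa and Ritzenthaler \cite{BR} found good recursive towers for every $q\ge4$.

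For $q=2$ and $q=3$, the records have come from class field towers and the Golod--Shafarevich theorem. This line of work began with Serre's bound $A(2)\ge 2/9$; see \cite[Section 2.1]{Beelen} for its history. Kuhnt \cite{Kuhnt} allowed wild ramification of bounded depth and reached $A(2)\ge 39/129$. Duursma and Mak \cite{DM} developed his method and obtained $A(2)\ge0.316999\cdots$. Recently Ma, Xing and Xing \cite[Theorems 1.1 and 1.2]{MXX} sharpened the criterion of \cite{DM} by means of the Zassenhaus filtration and deduced
\[
A(2)\ge0.317779\cdots\quad\text{and}\quad A(3)\ge0.496074\cdots .
\]

In this paper, we replace the count of generators and relations by an explicit matrix equation. Let $\Gamma$ be an extended Dynkin diagram of type $\widetilde A_n$ $(n\ge2)$, $\widetilde D_n$, $\widetilde E_6$ or $\widetilde E_7$, with its vertices numbered $1,\dots,r$ in any order. In Section \ref{sec:loop} we attach to the vertices square-zero matrices $e_i\in\Mat_d(\F_p[z])$, and we put $u_i(x)=1+xe_i$. Let $\sigma$ act on matrices of polynomials or power series in $z$ by raising each coefficient to the $q$-th power.

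Two local quantities enter the criterion. For $a\in\Z^r$, the number $D_i(a)$ is the supremum of the weights of the chains of roots starting at the vertex $i$; see Definition \ref{def:chain}. For a Laurent series $f=\sum c_m\pi^m$ and $\rho>0$, we put
\[
\omega_\pi(f,\rho)=\min\bigl\{\,m+p^{\operatorname{ord}_p(m)}\rho\ :\ m\ne0,\ c_m\neq0\,\bigr\},
\]
with $\min\emptyset=\infty$.

\begin{theorem}[Main tower criterion]\label{thm:criterion}
Let $k/\F_q$ be a function field of genus $g$. Let $T$ be a set of $t\ge1$ rational places of $k$, and let $S$ be a finite set of places disjoint from $T$. Let $f_1,\dots,f_r\in k^*$ have no poles outside $S\cup T$, and put
\[
U=u_1(f_1)\,u_2(f_2)\cdots u_r(f_r).
\]
Assume the following.
\begin{enumerate}
\item[(i)] For each $\gp\in T$, there is $R\in\GL_d(k[z])$ such that all coefficients of $R^{-1}U\sigma(R)-1$ vanish at $\gp$.
\item[(ii)] For each $\gp\in S$, there are a uniformizer $\pi$ at $\gp$ and a rational number $\rho_\gp>0$ such that
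\[
\omega_\pi(f_i,\rho_\gp)\ge D_i(a)\quad\text{for }1\le i\le r,\qquad\text{where } a=\bigl(-v_\gp(f_l)\bigr)_{1\le l\le r}.
\]
\end{enumerate}
Then the equation $\sigma(Y)=YU$ defines an infinite Galois extension of $k$ which is unramified outside $S$ and in which the places of $T$ split completely. Moreover,
\[
A(q)\ge\frac{t}{g-1+\frac12\sum_{\gp\in S}(\rho_\gp+1)\deg\gp}.
\]
\end{theorem}

We apply this criterion to the rational function field, with $S$ consisting of two rational places.

\begin{theorem}\label{thm:bounds}
The Ihara constants of $\F_2$ and $\F_3$ satisfy
\[
A(2)\ge\frac{12}{35}=0.342857\cdots\quad\text{and}\quad A(3)\ge\frac35=0.6 .
\]
\end{theorem}

Several ideas used here come from earlier work. Equations of the form $\sigma(Y)=YU$ go back to Lang \cite{Lang}. They describe the torsion of Drinfeld modules, which underlies the towers in \cite{Elkies,BBGS}. Our choice of $U$ is modelled on the Deligne--Lusztig varieties of Coxeter elements \cite{DL}. The principle that ramification is governed by conjugation with the product $\cdots\sigma^{-2}(U)\sigma^{-1}(U)$ is due to Abrashkin \cite{Abrashkin}. Imai \cite{Imai} has bounded the ramification of unitriangular equations in terms of the valuations of the matrix entries. Our proof of the ramification estimate is self-contained. It follows the idea, familiar from Fontaine \cite{Fontaine} and Abbes--Saito \cite{AS}, of measuring ramification by the size of a disc over which a covering splits.

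The plan of the paper is as follows. Section \ref{sec:2} introduces the matrices, the root chains and the tower. Section \ref{sec:3} shows that the tower is infinite. Section \ref{sec:4} bounds the different and proves Theorem \ref{thm:criterion}. Section \ref{sec:5} proves Theorem \ref{thm:bounds} and compares it with earlier results.

\section{Loop groups and Lang towers}\label{sec:2}

\subsection{Root elements}\label{sec:loop}
Let $\alpha_1,\dots,\alpha_r$ be the standard basis of $\Z^r$. We equip $\Z^r$ with the symmetric bilinear form determined by
\begin{equation}\label{eq:form}
\tfrac12(\beta,\beta)=\sum_i n_i^2-\sum_{\{i,l\}\text{ an edge of }\Gamma}n_in_l
\qquad\text{for }\beta=\sum_i n_i\alpha_i .
\end{equation}
Fix an extending vertex $o$ of $\Gamma$. The other vertices correspond to the simple roots $\bar\alpha_i$ of a finite root system $\Phi$. Let $\bar\alpha_o$ be the negative of the highest root. The linear map $\beta\mapsto\bar\beta$ with $\alpha_i\mapsto\bar\alpha_i$ preserves the bilinear forms. In particular, \eqref{eq:form} is positive semidefinite.

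Let $\fg$ be the complex simple Lie algebra of type $\Phi$. Let $\fg_\Z$ be the $\Z$-span of a Chevalley basis with root vectors $X_\alpha$. We use the following standard facts \cite[Sections 25.5 and 27.1]{Humphreys}. The operators $(\operatorname{ad}X_\alpha)^b/b!$ preserve $\fg_\Z$, and every finite-dimensional $\fg$-module contains a lattice stable under $\fg_\Z$ and all $X_\alpha^b/b!$.

For the types under consideration, $\fg$ has a minuscule module $V$. Its dimension $d$ is $8$ for $D_4$ and $27$ for $E_6$. A lattice as above identifies $\fg_\Z$ with a Lie subring of $\Mat_d(\Z)$. The weights of $V$ pair with every root to give $0$ or $\pm1$, so $X_\alpha^2=0$. Put
\[
e_i=X_{\bar\alpha_i}\quad(i\ne o),\qquad e_o=zX_{\bar\alpha_o},\qquad u_i(x)=1+xe_i .
\]
Then $u_i(x)u_i(x')=u_i(x+x')$ and $\det u_i(x)=1$. If the vertices $i$ and $l$ are not adjacent, then $u_i$ and $u_l$ commute.

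For $\beta=\sum n_i\alpha_i$ with all $n_i\ge0$, let $\fg_\beta\subseteq\Mat_d(\Z[z])$ be $z^{n_o}$ times the part of $\fg_\Z$ of weight $\bar\beta$. Thus $e_i\in\fg_{\alpha_i}$, and $\fg_\beta=0$ unless $(\beta,\beta)\le2$. For $X\in\fg_\beta$, we have
\begin{equation}\label{eq:conj}
u_l(x)\,X\,u_l(x)^{-1}=\sum_{b\ge0}x^b\,\frac{(\operatorname{ad}e_l)^bX}{b!},
\qquad\text{with }\ \frac{(\operatorname{ad}e_l)^bX}{b!}\in\fg_{\beta+b\alpha_l}.
\end{equation}
These are identities over $\Z[z,x]$. We keep the same notation after reduction modulo $p$.

\subsection{Root chains}
The next definition records the terms that can occur when \eqref{eq:conj} is iterated.

\begin{definition}\label{def:chain}
Let $(b_{j,l})_{j\ge0,\,1\le l\le r}$ be nonnegative integers, almost all zero, with $b_{0,l}=0$ for $l\ge i$. Start from $\alpha_i$. In \emph{round} $j=0,1,2,\dots$, add successively
\[
b_{j,r}\alpha_r,\quad b_{j,r-1}\alpha_{r-1},\quad\dots,\quad b_{j,1}\alpha_1 .
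\]
We call $(b_{j,l})$ an \emph{$i$-chain} if every vector $\beta$ met in this process satisfies $(\beta,\beta)\le2$. For $a\in\Z^r$, the \emph{weight} of the chain is $\sum_{j,l}q^{-j}b_{j,l}a_l$. We denote by $D_i(a)$ the supremum of the weights of all $i$-chains.
\end{definition}

Let $\beta_j$ be the vector reached at the end of round $j$. Let $H_j$ be the value at $\beta_j$ of the linear form $\alpha_l\mapsto a_l$. The sequence $H_j$ is eventually constant, and summation by parts gives
\begin{equation}\label{eq:abel}
a_i+\text{weight}=H_0+\sum_{j\ge1}\frac{H_j-H_{j-1}}{q^{j}}=\Bigl(1-\frac1q\Bigr)\sum_{j\ge0}\frac{H_j}{q^{j}} .
\end{equation}

\subsection{The Lang tower}
Let $U$ be as in Theorem \ref{thm:criterion}, and let $\bar k$ be an algebraic closure of $k$. By Lang's theorem \cite{Lang}, the morphism $Y\mapsto Y^{-1}\sigma(Y)$ of a connected algebraic group over $\F_q$ is surjective. Hence, for each $N\ge1$, the equation
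\begin{equation}\label{eq:lang}
\sigma(Y)=YU
\end{equation}
has a solution $Y\in\GL_d(\bar k[z]/z^N)$. The solutions in $\Mat_d(\bar k[z]/z^N)$ are then exactly the matrices $\gamma Y$ with $\gamma\in\Mat_d(\F_q[z]/z^N)$.

An inverse limit of nonempty finite sets is nonempty, so we may fix a solution $Y\in\GL_d(\bar k[[z]])$. Let $K_N$ be the field generated over $k$ by the coefficients of $Y$ modulo $z^N$. It contains the coefficients of all solutions modulo $z^N$. We call $K_1\subseteq K_2\subseteq\cdots$ the \emph{Lang tower} of $U$.

\begin{lemma}\label{lem:etale}
Each $K_N/k$ is a finite Galois extension. If all $f_i$ are regular at a place $\gp$, then $\gp$ is unramified in $K_N$, and the coefficients of $Y$ are integral over $\cO_\gp$. If a rational place $\gp$ satisfies condition \textup{(i)} of Theorem \ref{thm:criterion}, then it splits completely in $K_N$.
\end{lemma}

\begin{proof}
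Modulo $z^N$, equation \eqref{eq:lang} expresses the $q$-th power of each of the $d^2N$ unknown coefficients as a linear form in these coefficients. Its Jacobian is minus right multiplication by $U$. So it defines a finite \'etale scheme over any subring $\cO\subseteq k$ containing $\F_q$ for which $U\in\GL_d(\cO[z]/z^N)$. The field $K_N$ is the splitting field of this scheme. Taking $\cO=k$ and $\cO=\cO_\gp$ gives the first two assertions.

Now let $R$ be as in (i). The matrix $YR$ solves \eqref{eq:lang} with $U$ replaced by $U'=R^{-1}U\sigma(R)$, and it generates the same fields $K_N$. The special fibre of the finite \'etale $\cO_\gp$-scheme attached to $U'$ is given by $\sigma(Y)=Y$. All its points are rational over $\F_q$, so $\gp$ splits completely.
\end{proof}

\section{Infinitude of the tower}\label{sec:3}

Let $W=\langle s_1,\dots,s_r\rangle$ be the Coxeter group of $\Gamma$. It is infinite and irreducible. By a theorem of Speyer \cite{Speyer}, in such a group the word $(s_1s_2\cdots s_r)^m$ is reduced for every $m\ge1$.

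\begin{lemma}\label{lem:bruhat}
Let $F$ be a finite field of characteristic $p$, let $m\ge1$, and let $x_{j,i}\in F^*$. Then
\[
\prod_{j=1}^{m}u_1(x_{j,1})\,u_2(x_{j,2})\cdots u_r(x_{j,r})\neq1 .
\]
\end{lemma}

\begin{proof}
Let $G$ be the simply connected Chevalley group of type $\Phi$, with root subgroups $\xi_\alpha$. The matrix $u_i(x)$ is the image in $\GL_d$ of $\xi_{\bar\alpha_i}(x')$, where $x'=x$ for $i\ne o$ and $x'=xz$ for $i=o$.

Let $B$ consist of the elements of $G(F[[z^{-1}]])$ whose reduction lies in the Borel subgroup of $G(F)$ attached to the negative roots. By Iwahori and Matsumoto \cite{IM}, the group $B$ belongs to a Tits system of $G(F((z^{-1})))$ with Weyl group $W$. For $x\in F^*$, the reflection $s_i$ is represented by
\[
\xi_{-\bar\alpha_i}(-1/x')\,\xi_{\bar\alpha_i}(x')\,\xi_{-\bar\alpha_i}(-1/x').
\]
The two outer factors lie in $B$, so $\xi_{\bar\alpha_i}(x')\in Bs_iB$.

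Since $(s_1\cdots s_r)^m$ is reduced, the product in the lemma is the image of an element of $B(s_1\cdots s_r)^mB$. This double coset is disjoint from $B$. The kernel of the representation on $V$ is central, hence contained in $B$. The lemma follows.
\end{proof}

\begin{proposition}\label{prop:infinite}
The degrees $[K_N:k]$ tend to infinity.
\end{proposition}

\begin{proof}
Otherwise all coefficients of $Y$ lie in a single finite extension $K/k$. Choose a place $\gP$ of $K$ at which all $f_i$ are units, and let $\F_{q^m}$ be its residue field. By Lemma \ref{lem:etale}, we can reduce $Y$ modulo $\gP$. Since $\det U=1$, we have $\det Y\in\F_q[[z]]^*$, so the reduction $\bar Y$ is invertible. Iterating \eqref{eq:lang} gives
\[
\bar Y=\sigma^m(\bar Y)=\bar Y\,\bar U\sigma(\bar U)\cdots\sigma^{m-1}(\bar U).
\]
After cancelling $\bar Y$, this contradicts Lemma \ref{lem:bruhat}.
\end{proof}

\section{Upper bound for the different and the tower criterion}\label{sec:4}

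Fix $N\ge1$, a place $\gp\in S$ and a place $\gP$ of $K_N$ above it. Let $\pi$, $\rho=\rho_\gp$ and $a$ be as in condition (ii). Write $E=\kappa((\pi))$ for the completion of $k$ at $\gp$, and $E'$ for the completion of $K_N$ at $\gP$. Let $v$ be the valuation of an algebraic closure $\bar E\supseteq E'$ with $v(\pi)=1$.

In the next two subsections, all matrices are taken modulo $z^N$. The valuation of a matrix is the least valuation of its coefficients.

\subsection{Conjugates of the root elements}
Put
\[
U_i=u_1(f_1)\cdots u_{i-1}(f_{i-1})\quad\text{and}\quad \Theta_i=YU_i\,e_i\,U_i^{-1}Y^{-1}.
\]
The matrix $\Theta_i$ has coefficients in $E'$, and $\Theta_i^2=0$. The following bound is independent of $N$.

\begin{lemma}\label{lem:theta}
We have $v(\Theta_i)\ge-D_i(a)$.
\end{lemma}

\begin{proof}
The map $\sigma$ is bijective over $\bar E$, and \eqref{eq:lang} gives $Y=\sigma^{-1}(Y)\sigma^{-1}(U)$. Hence, for every $J\ge1$,
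\[
YU_i=\sigma^{-J}(Y)\,P,\qquad\text{where }P=\sigma^{-J}(U)\cdots\sigma^{-1}(U)\,U_i .
\]
Expand $Pe_iP^{-1}$ by applying \eqref{eq:conj} to the factors $u_l(f_l^{1/q^j})$ of $P$, from right to left. A term vanishes as soon as it passes through some $\fg_\beta$ with $(\beta,\beta)>2$. The remaining terms are indexed by $i$-chains. The term of the chain $(b_{j,l})$ is a matrix over $\F_p[z]$ multiplied by
\[
\prod_{j,l}f_l^{\,b_{j,l}/q^j}.
\]
The valuation of this product is minus the weight of the chain. Therefore $v(Pe_iP^{-1})\ge-D_i(a)$, and
\[
v(\Theta_i)\ge-D_i(a)+q^{-J}\bigl(v(Y)+v(Y^{-1})\bigr).
\]
Since $N$ is fixed, $v(Y)$ and $v(Y^{-1})$ are finite. Letting $J\to\infty$ proves the lemma.
\end{proof}

\subsection{Deformation of the uniformizer}

\begin{proposition}\label{prop:different}
The different exponent and the ramification index of $\gP$ over $\gp$ satisfy
\[
d(\gP|\gp)\le(\rho+1)\,e(\gP|\gp).
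\]
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1. Deform $\pi$.}
Choose a finite extension $\Omega$ of $E'$ containing an element $\varpi$ with $v(\varpi)=\rho$. Let $\varepsilon$ be a new variable and put $\Lambda=\cO_\Omega[[\varepsilon]]$. This is a regular local ring, so it is integrally closed. Define a ring homomorphism
\[
\tau:E\longrightarrow\Lambda[1/\pi],\qquad
\tau\Bigl(\sum c_m\pi^m\Bigr)=\sum c_m\pi^m(1+\varpi\varepsilon)^m .
\]
It maps $\cO_E$ into $\Lambda$. Since $E'/E$ is separable, Hensel's lemma extends $\tau$ to a homomorphism $E'\to\Omega[[\varepsilon]]$ with $\tau(x)\equiv x\pmod\varepsilon$ for all $x\in E'$.

\smallskip
\noindent\textbf{Step 2. Show that $\tau(\cO_{E'})\subseteq\Lambda$.}
Put $h_i=\tau(f_i)-f_i$. If $p^s$ divides $m$, then $(1+\varpi\varepsilon)^m-1$ is divisible by $(\varpi\varepsilon)^{p^s}$ in $\Lambda$. Hence $h_i\in\varepsilon\Omega[[\varepsilon]]$, and all its coefficients have valuation at least $\omega_\pi(f_i,\rho)$. By condition (ii) and Lemma \ref{lem:theta}, the coefficients of $h_i\Theta_i$ lie in $\varepsilon\Lambda$.

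Since $\tau(u_i(f_i))=u_i(h_i)u_i(f_i)$, we have $\tau(U)U^{-1}=\prod_{i=1}^rU_iu_i(h_i)U_i^{-1}$. Thus
\[
Q:=Y\tau(U)U^{-1}Y^{-1}=(1+h_1\Theta_1)\cdots(1+h_r\Theta_r).
\]
Its inverse $Q^{-1}=(1-h_r\Theta_r)\cdots(1-h_1\Theta_1)$ has coefficients in $\Lambda$.

Let $\sigma$ act on $\Omega[[\varepsilon]]$ as the $q$-th power map, so that it commutes with $\tau$. Put $Z=\tau(Y)Y^{-1}$. By \eqref{eq:lang}, we have $\sigma(Z)=ZQ$, and so
\[
Z=\sigma^j(Z)\,\sigma^{j-1}(Q^{-1})\cdots\sigma(Q^{-1})\,Q^{-1}\qquad\text{for all }j\ge1 .
\]
As $Z\equiv1\pmod\varepsilon$, we have $\sigma^j(Z)\equiv1\pmod{\varepsilon^{q^j}}$. It follows that $Z$ has coefficients in $\Lambda$. Hence $\tau(Y)=ZY$ has coefficients in $\Lambda[1/\pi]$.

The coefficients of $Y$ generate $E'$ as an $E$-algebra, so $\tau(E')\subseteq\Lambda[1/\pi]$. If $x\in\cO_{E'}$, then $\tau(x)$ is moreover integral over $\tau(\cO_E)\subseteq\Lambda$. Therefore $\tau(x)\in\Lambda$.

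\smallskip
\noindent\textbf{Step 3. Read off the different.}
The map sending $x\in E'$ to the coefficient of $\varepsilon$ in $\tau(x)$ is a derivation. It equals $\varpi\pi\,d/d\pi$ on $E$, hence also on $E'$ by separability. Apply Step 2 to a uniformizer $\pi'$ of $E'$. We obtain $v(\varpi\pi\,d\pi'/d\pi)\ge0$, that is,
\[
v(d\pi/d\pi')\le\rho+1 .
\]
The residue fields are finite, so $d\pi/d\pi'$ generates the different of $E'/E$; see \cite[Chapter III, \S7]{Serre}. Thus the left-hand side equals $d(\gP|\gp)/e(\gP|\gp)$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:criterion}}
By Lemma \ref{lem:etale}, each $K_N/k$ is Galois and unramified outside $S$, and the places of $T$ split completely in it. In particular, $K_N$ has full constant field $\F_q$ and at least $t[K_N:k]$ rational places. This number tends to infinity by Proposition \ref{prop:infinite}. Hence $g(K_N)\to\infty$ by the Hasse--Weil bound. The Hurwitz genus formula and Proposition \ref{prop:different} give
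\[
g(K_N)-1\le[K_N:k]\Bigl(g-1+\frac12\sum_{\gp\in S}(\rho_\gp+1)\deg\gp\Bigr).
\]
Dividing the number of rational places by the genus and letting $N\to\infty$ gives the stated bound. \qed

\section{New lower bounds for Ihara constants over $\F_2$ and $\F_3$}\label{sec:5}

\subsection{Two explicit towers}
We take $k=\F_q(y)$ and name its rational places by the values of $y$. We begin with the simpler of the two towers.

\begin{theorem}\label{thm:A3}
We have $A(3)\ge3/5$.
\end{theorem}

\begin{proof}
Let $\Gamma=\widetilde D_4$, with centre $1$ and leaves $2,3,4,5$. Put
\[
f_1=\frac{y}{(y^2-1)^3},\qquad f_2=f_3=f_4=f_5=y^3-y,\qquad T=\{0,\infty\},\qquad S=\{1,-1\}.
\]
For $\beta\in\Z^5$, let $C$ be its coordinate at the centre and $L$ the sum of its coordinates at the leaves. Then $(\beta,\alpha_1)=2C-L$. If $(\beta,\beta)\le2$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:D4}
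|2C-L|\le2 .
\end{equation}

\smallskip
\noindent\textbf{Step 1. The split places.}
All $f_i$ vanish at $y=0$, so condition (i) holds there with $R=1$. At $y=\infty$, take $R=u_2(-y)\cdots u_5(-y)$. Then $U=u_1(f_1)R\,\sigma(R)^{-1}$, and so
\[
R^{-1}U\sigma(R)=1+f_1\,R^{-1}e_1R .
\]
By \eqref{eq:conj}, and \eqref{eq:D4} with $C=1$, the matrix $R^{-1}e_1R$ is a polynomial of degree at most $4$ in $y$. Since $f_1$ has a zero of order $5$ at $\infty$, condition (i) holds.

\smallskip
\noindent\textbf{Step 2. The root chains.}
At both places of $S$ we have $a=(3,-1,-1,-1,-1)$. Consider an $i$-chain, and let $(C_j,L_j)$ be the values of $(C,L)$ at $\beta_j$. In each round the leaves are added before the centre. So for $j\ge1$ the chain passes through $(C_{j-1},L_j)$, and \eqref{eq:D4} gives
\[
2C_j-2\le L_j\le2C_{j-1}+2 .
\]
Hence $C_j\le C_{j-1}+2$.

If $i$ is the centre, then $\beta_0=\alpha_1$. If $i$ is a leaf, then \eqref{eq:form} allows no further leaf to be added in round $0$. In that case $L_0=1$, and $C_0\le1$ by \eqref{eq:D4}. In both cases $C_j\le2j+1$, and
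\[
H_j=3C_j-L_j\le C_j+2\le2j+3\qquad\text{for all }j\ge0.
\]
If $i$ is a leaf, we have the better bound $H_0\le2$. Since $\sum_{j\ge0}(2j+3)3^{-j}=6$, formula \eqref{eq:abel} gives
\[
D_1(a)\le\tfrac23\cdot6-3=1,\qquad D_i(a)\le\tfrac23\cdot5+1=\tfrac{13}3\quad(2\le i\le5).
\]

\smallskip
\noindent\textbf{Step 3. The bound.}
Take $\rho=10/3$ and any uniformizer $\pi$ at $y=\pm1$. The expansion of $f_1$ begins with $\pi^{-3}$, so
\[
\omega_\pi(f_1,\rho)\ge\min(-3+3\rho,\,-2+\rho)=\tfrac43 .
\]
For a leaf $i$, we have $\omega_\pi(f_i,\rho)=1+\rho=13/3$. Thus condition (ii) holds, and Theorem \ref{thm:criterion} yields
\[
A(3)\ge\frac{2}{-1+\frac{13}{3}}=\frac35 .\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:A2}
We have $A(2)\ge12/35$.
\end{theorem}

\begin{proof}
Let $\Gamma=\widetilde E_6$. It has a centre and three arms, and each arm consists of a middle vertex and a leaf. We number the middle vertices $1,2,3$, the leaves $4,5,6$ and the centre $7$. Put $\pi=y^2+y$ and
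\[
f_1=f_2=f_3=\pi^{-2},\qquad f_4=f_5=f_6=\pi,\qquad f_7=\pi^2,\qquad T=\{\infty\},\qquad S=\{0,1\}.
\]
Note that $\pi$ is a uniformizer at both places of $S$.

Let $\beta\ne0$ have nonnegative coordinates and satisfy $(\beta,\beta)\le2$. Let $C$ be its coordinate at the centre. Let $M$ and $L$ be the sums of its coordinates at the middle vertices and at the leaves. Pair $\beta$ with $\alpha_7$ and with $\alpha_1+\alpha_2+\alpha_3$, whose squared lengths are $2$ and $6$. The Cauchy--Schwarz inequality and integrality give
\begin{equation}\label{eq:E6}
|2C-M|\le2,\qquad|2M-3C-L|\le3 .
\end{equation}
Substitution in \eqref{eq:form} gives three further facts.
\begin{enumerate}
\item[(a)] If no two vertices in the support of $\beta$ are adjacent, then $\beta$ is one of the $\alpha_i$.
\item[(b)] If $M\le1$, then $C\le1$ and $L\le1$.
\item[(c)] If $C=0$ and $L=1$, then $M\le1$.
\end{enumerate}

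\smallskip
\noindent\textbf{Step 1. The split place.}
Take $R=u_4(y)u_5(y)u_6(y)u_7(y^2)$. Its factors commute, so $U=u_1(f_1)u_2(f_2)u_3(f_3)\,R\,\sigma(R)^{-1}$. Therefore
\[
R^{-1}U\sigma(R)=\prod_{i=1}^3\bigl(1+\pi^{-2}R^{-1}e_iR\bigr).
\]
By \eqref{eq:conj} and (b), each term of $R^{-1}e_iR$ has degree $2C+L\le3$ in $y$. Since $\pi^{-2}$ has a zero of order $4$ at $\infty$, condition (i) holds.

\smallskip
\noindent\textbf{Step 2. The root chains.}
At both places of $S$ we have $a=(2,2,2,-1,-1,-1,-2)$. Consider an $i$-chain, and let $(C_j,M_j,L_j)$ be the values of $(C,M,L)$ at $\beta_j$. By \eqref{eq:E6},
\begin{equation}\label{eq:H}
H_j=2M_j-2C_j-L_j\le C_j+3 .
\end{equation}
In each round the middle vertices are added last. So for $j\ge1$ the chain passes through $(C_j,M_{j-1},L_j)$. Then \eqref{eq:E6} gives $2C_j\le M_{j-1}+2$ and $2M_j-3\le3C_j+L_j\le2M_{j-1}+3$. Consequently,
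\begin{equation}\label{eq:rec}
M_j\le M_{j-1}+3\quad\text{and}\quad H_j\le\lfloor M_{j-1}/2\rfloor+4\qquad\text{for }j\ge1 .
\end{equation}
We shall use the sum
\begin{equation}\label{eq:sum}
\sum_{j\ge1}\frac{\lfloor3j/2\rfloor+4}{2^{j}}=\frac52+\frac74+\frac88+\frac{10}{16}+\cdots=\frac{20}3 .
\end{equation}

Suppose that $i$ is the centre. By (a), we have $C_0=1$ and $L_0=0$. So $M_0\le3$ by \eqref{eq:E6}, and $H_0\le4$ by \eqref{eq:H}. By \eqref{eq:rec}, we have $M_{j-1}\le3j$ and $H_j\le\lfloor3j/2\rfloor+4$ for $j\ge1$. Now \eqref{eq:abel} and \eqref{eq:sum} give
\[
D_7(a)\le\frac12\Bigl(4+\frac{20}3\Bigr)+2=\frac{22}3 .
\]

Suppose next that $i$ is not the centre. By (a) and (c), we have $C_0=0$ and $M_0\le1$. Applying (b) to $(C_1,M_0,L_1)$ gives $C_1\le1$ and $L_1\le1$. Hence $M_1\le3$ by \eqref{eq:E6}, and $H_1\le4$ by \eqref{eq:H}. By \eqref{eq:rec}, we have $H_{j+1}\le\lfloor3j/2\rfloor+4$ for $j\ge1$. Thus \eqref{eq:sum} gives
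\[
\sum_{j\ge2}\frac{H_j}{2^{j}}\le\frac{10}3 .
\]
If $i$ is a middle vertex, then $\beta_0=\alpha_i$ and $H_0=2$. So
\[
D_i(a)\le\frac12\Bigl(2+\frac42+\frac{10}3\Bigr)-2=\frac53\qquad(i=1,2,3).
\]
If $i$ is a leaf, then $L_0=L_1=1$. Hence $H_0=2M_0-1\le1$. Also $H_1$ is odd, so $H_1\le3$. Thus
\[
D_i(a)\le\frac12\Bigl(1+\frac32+\frac{10}3\Bigr)+1=\frac{47}{12}\qquad(i=4,5,6).
\]

\smallskip
\noindent\textbf{Step 3. The bound.}
Take $\rho=35/12$. Then
\begin{gather*}
\omega_\pi(\pi^{-2},\rho)=-2+2\rho=\frac{23}6\ge\frac53,\qquad
\omega_\pi(\pi,\rho)=1+\rho=\frac{47}{12},\\
\omega_\pi(\pi^2,\rho)=2+2\rho=\frac{47}6\ge\frac{22}3 .
\end{gather*}
Thus condition (ii) holds at both places of $S$, and Theorem \ref{thm:criterion} yields
\[
A(2)\ge\frac1{-1+\frac{47}{12}}=\frac{12}{35}.
\]
Together with Theorem \ref{thm:A3}, this proves Theorem \ref{thm:bounds}.
\end{proof}

\subsection{Comparison with the previous methods}
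The bound in Theorem \ref{thm:criterion} has the same shape as the last bound in \cite[Theorem 1.1]{MXX}, with $\rho_\gp+1$ in the role of the conductor exponent. The difference lies in the source of infinitude. In \cite{DM,MXX}, the inertia groups are elementary abelian, and the conductor must be large enough for the generators to outweigh the relations. The examples in \cite{MXX} use base fields of genus $334$ and $601$ and several dozen ramified places. A Lang tower is infinite as soon as all $f_i$ are nonzero, and two ramified places of the rational function field suffice. The numerical comparison is as follows.

\begin{center}
\begin{tabular}{cccc}
\toprule
$q$ & Lower bound in \cite{MXX} & Theorem \ref{thm:bounds} & Upper bound $\sqrt q-1$\\
\midrule
$2$ & $0.317779\cdots$ & $0.342857\cdots$ & $0.414213\cdots$\\
$3$ & $0.496074\cdots$ & $0.6$ & $0.732050\cdots$\\
\bottomrule
\end{tabular}
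\end{center}

\begin{remark}
For a square $q=\ell^2$, Theorem \ref{thm:criterion} recovers Ihara's optimal bound. Take the $4$-cycle $\widetilde A_3$, with opposite pairs of vertices $\{1,2\}$ and $\{3,4\}$. Put $f_1=f_2=y$, $f_3=f_4=y^\ell$, $T=\{0\}$, $S=\{\infty\}$ and $\pi=1/y$. Along a chain, the coordinate sums over the two pairs differ by at most $1$, so each grows by at most $2$ in a round. Hence $D_1,D_2\le2/(\ell-1)$ and $D_3,D_4\le2\ell/(\ell-1)$. Condition (ii) holds with $\rho=(\ell+1)/(\ell-1)$, and we obtain $A(\ell^2)\ge\ell-1$.

For $q=2$ and $q=3$, our bounds do not reach $\sqrt q-1$. The exact values of $A(2)$ and $A(3)$ remain open.
\end{remark}

\end{document}
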